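\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\IG}{IG}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\rA}{\mathrm{A}}
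\newcommand{\rB}{\mathrm{B}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\PW}{{}^{\mathrm P}\mathrm{W}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title{Residual categories for coadjoint varieties\\ over an arbitrary base}
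\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kuznetsov and Smirnov conjectured that a coadjoint variety has an invariant rectangular Lefschetz collection whose residual category is zero or the derived category of a Dynkin quiver. They proved this in types $\rA_n$ and $\rD_n$, in the second case over algebraically closed fields of characteristic zero. We prove it over~$\bZ$ in all Dynkin types, and extend it to all inner and outer forms over an arbitrary base, where hereditary algebras of non-simply laced types appear. In type $\rA_{2k}$ we also construct a Lefschetz collection for a square root of the polarization with residual category of type $\rA_{2k}$, answering a question of Kuznetsov and Smirnov.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the structure of derived categories of coadjoint homogeneous varieties, and the way it depends on the base.

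Dubrovin's conjecture~\cite{Du} relates exceptional collections on a Fano variety $X$ to its big quantum cohomology. Kuznetsov and Smirnov~\cite{KS20,KS} proposed that small quantum cohomology governs the behaviour of such collections under the twist by $\cO(1)$. To explain this we need some terminology. We write $\D(-)$ for the category of perfect complexes over a scheme or an algebra. Assume that $\omega_X\cong\cO(-m)$. Given a semiorthogonal decomposition
\begin{equation}\label{eq:lefschetz}
\D(X)=\langle\cR,\cA,\cA(1),\dots,\cA(m-1)\rangle,
\end{equation}
one says that the twists of $\cA$ form a {\sf rectangular Lefschetz collection} with {\sf residual category}~$\cR$. The category $\cR$ should correspond to the part of the spectrum of small quantum cohomology on which the canonical class vanishes.

Let $\rG$ be a split simple group; we always assume that its rank is at least~$2$. Let $\theta$ be the highest short root (in simply laced types all roots count as short). The {\sf coadjoint variety} is $X=\rG/\rP$, where $\rP$ is the parabolic subgroup associated with~$\theta$. The weight $\theta$ defines $\cO(1)$, and $m=h-1$, where $h$ is the Coxeter number. Let $\sQ$ be the subdiagram of short simple roots in the Dynkin diagram, oriented so that each vertex is a source or a sink:
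\begin{equation*}
\begin{array}{|c|c|c|c|c|c|c|c|c|c|}
\hline
\rG&\rA_n&\rB_n&\rC_n&\rD_n&\rE_6&\rE_7&\rE_8&\rF_4&\rG_2\\
\hline
m&n&2n-1&2n-1&2n-3&11&17&29&11&5\\
\hline
\sQ&\rA_n&\rA_1&\rA_{n-1}&\rD_n&\rE_6&\rE_7&\rE_8&\rA_2&\rA_1\\
\hline
\end{array}
\end{equation*}
In the four classical types $X$ is $\Fl(1,n;n+1)$, a quadric of dimension $2n-1$, $\IG(2,2n)$, and $\OG(2,2n)$. The quantum cohomology computations of Perrin and Smirnov~\cite{PS} led to the following prediction.

\begin{conjecture}[{\cite[Conjecture~1.8]{KS}}]\label{conj}
Over an algebraically closed field of characteristic zero, a coadjoint variety $X$ has an $\Aut(X)$-invariant rectangular Lefschetz exceptional collection whose residual category is zero in type $\rA_{2k}$, and is the derived category of representations of $\sQ$ in all other types.
\end{conjecture}

The main theorem of~\cite{KS} establishes this in types $\rA_n$ and $\rD_n$; in type $\rA_n$ the proof works over any field. Types $\rB_n$ and $\rG_2$ are treated in~\cite{KS20}, type $\rC_n$ in~\cite{CMKMPS}, and type $\rF_4$ in~\cite{BKS}. For a Lefschetz collection of maximal length in type $\rE_6$ see~\cite{Bo}. The computations in types $\rC$, $\rD$, $\rE$, and $\rF$ rely on the Borel--Bott--Weil theorem, which fails in positive characteristic.

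Over more general bases the following is known. Samokhin and van der Kallen~\cite{SvdK} constructed full exceptional collections on all $\rG/\rP$ over~$\bZ$, but these do not come with a Lefschetz structure. Semiorthogonal decompositions for twisted flag varieties are studied in~\cite{AS}, and for orthogonal Grassmannians of quadric fibrations in~\cite{Sh}.

Our first result removes the assumptions on the field and on the Dynkin type.

\begin{theorem}\label{thm:integers}
Let $X$ be the coadjoint variety of a split simple group $\rG$ over~$\bZ$. There is a decomposition~\eqref{eq:lefschetz} in which $\cA$ and $\cR$ are generated by $\Aut(\rG)$-invariant exceptional collections, and
\begin{enumerate}
\item $\cR=0$ if $\rG$ has type $\rA_{2k}$;
\item $\cR\cong\D(\bZ\sQ)$ in all other types, where $\bZ\sQ$ is the path algebra.
\end{enumerate}
The same holds after base change to any commutative ring.
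\end{theorem}

By~\cite{De} we have $\Aut(X)=\Aut(\rG)$, except in type $\rG_2$, where $X$ is also the coadjoint variety of type~$\rB_3$. So Conjecture~\ref{conj} holds in every characteristic.

The second result removes the assumption that the group is split. Let $\cG$ be a form of $\rG$ over a quasi-compact quasi-separated scheme $S$, and let $\cX\to S$ be the scheme of its parabolic subgroups of the same type as~$\rP$. The form defines a torsor under the group $\Gamma$ of diagram automorphisms. Outside type $\rA_{2k}$ this group acts on $\sQ$, and we denote by $\cQ$ the twist of the path algebra $\cO_S\sQ$ by the torsor.

\begin{theorem}\label{thm:forms}
There is an $S$-linear semiorthogonal decomposition
\begin{equation*}
\D(\cX)=\langle\cR,\cA,\cA(1),\dots,\cA(m-1)\rangle
\end{equation*}
which \'etale locally on $S$ is the one of Theorem~\textup{\ref{thm:integers}}. In type $\rA_{2k}$ we have $\cR=0$. Otherwise $\cR$ is equivalent to the category of $\xi$-twisted perfect complexes of $\cQ$-modules, where $\xi\in H^2_{\textup{\'et}}(S,\Gm)$ is a Tits class of~$\cG$. The class $\xi$ vanishes if $\cG$ is quasi-split or of exceptional type.
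\end{theorem}

For instance, quasi-split groups of types ${}^2\rA_{2k+1}$, ${}^2\rD_n$, ${}^2\rE_6$, and ${}^3\rD_4$ over a field give hereditary algebras whose valued graphs are the folded diagrams. Thus the Dynkin types $\rB$, $\rC$, $\rF_4$, and $\rG_2$ also occur as types of residual categories.

The third result concerns type $\rA_{2k}$. Here the singularity of type $\rA_{2k}$ is visible in quantum cohomology only at the ``skew-canonical'' value $(1,-1)$ of the quantum parameters, and \cite[Remark~1.10]{KS} asks for its categorical counterpart. This value is fixed by the composition of the outer automorphism with the grading action of a primitive $2m$-th root of unity. This suggests replacing the twist by $\cO(1)=\cO(1,1)$ by a square root.

\begin{theorem}\label{thm:skew}
Let $X=\Fl(1,n;n+1)$ over $\bZ$ with $n=2k$, let $\sigma$ be the diagram involution, and set $\Psi(F):=\sigma_*F\otimes\cO(0,1)$, so that $\Psi^2$ is the twist by $\cO(1,1)$. There is a subcategory $\cC$ generated by an exceptional collection of length $k$ such that
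\begin{equation*}
\D(X)=\langle\cR,\cC,\Psi(\cC),\dots,\Psi^{2n-1}(\cC)\rangle,\qquad \cR\cong\D(\bZ\sQ),
\end{equation*}
where $\sQ$ has type $\rA_n$.
\end{theorem}

The proofs use Demazure functors (cf.~\cite{AK}) twisted by a real weight, which we call the slope. Twisting by rounded divisors on Bott--Samelson varieties, and the resulting wall crossing formulas, are known at the level of K-theory from the work of Koncki and Weber~\cite{KW}. In~\S\ref{sec:tools} we attach a family of semiorthogonal decompositions to each slope. This adapts the method of~\cite{SvdK}, which categorifies the basis of Steinberg~\cite{St}; the two dual families of generators and the induction on weights are taken from there, and the induction goes back to~\cite{An}. In~\S\ref{sec:split} we move the slope in the direction of~$\theta$. The wall crossings then follow the bipartite Coxeter element, and a maximum principle (Proposition~\ref{prop:maximum}) produces the Lefschetz structure. Twisted forms are treated in~\S\ref{sec:forms}.

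The results of~\S\ref{sec:tools} hold for every $\rG/\rP$, but we could not extend the maximum principle to this generality. In particular, we do not determine the residual categories of $\OG(k,2n)$ for $k\ge3$, and we do not treat the adjoint varieties of non-simply laced groups.

\section{Computational tools}\label{sec:tools}

In this section we work over $\bZ$, and $\rP$ is any parabolic subgroup.

\subsection{Conventions}

All functors are derived, subcategories are thick, and generation allows direct summands. An object $E$ is exceptional if $\RHom(E,E)=\bZ$. On a smooth projective scheme over $\bZ$ all $\RHom$ complexes are perfect, so exceptional collections generate admissible subcategories. We also use the standard fact that two semiorthogonal subcategories which generate $\D(X)$ form a semiorthogonal decomposition.

We take $\rG$ simply connected and pinned, set $Y=\rG/\rB$ and $X=\rG/\rP$, and let $\pi\colon Y\to X$ be the projection; recall that $\pi_*\pi^*\cong\mathrm{id}$. We denote by $\Lambda$ the weight lattice, by $\alpha_i$, $\omega_i$, $\rs_i$ the simple roots, fundamental weights and simple reflections in Bourbaki's numbering, and by $\rho$ the sum of the $\omega_i$. The line bundle $\cO(\lambda)$ on $Y$ is globally generated for dominant~$\lambda$. The Weyl group $\rW$ has length function $\ell$ and longest element $w_0$, and we fix a $\rW$-invariant Euclidean norm on $\Lambda_\bR$. The roots of the Levi subgroup of $\rP$ are called {\sf Levi roots}; its Weyl group $\rW_\rP$ has longest element $w_\rP$. A point $c\in\Lambda_\bR$ is {\sf generic} if $\langle c,\gamma^\vee\rangle\notin\bZ$ for all roots~$\gamma$.

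\subsection{Demazure functors with a slope}

Let $\pi_i\colon Y\to Y_i$ be the $\bP^1$-bundle associated with~$\alpha_i$. For a word $\bi=(i_1,\dots,i_l)$ put
\begin{equation*}
Z_\bi:=Y\times_{Y_{i_1}}Y\times_{Y_{i_2}}\dots\times_{Y_{i_l}}Y,\qquad
w:=\rs_{i_1}\cdots\rs_{i_l},\qquad
\gamma_k:=\rs_{i_1}\cdots\rs_{i_{k-1}}\alpha_{i_k}.
\end{equation*}
Let $p_0,\dots,p_l\colon Z_\bi\to Y$ be the projections and let $D_k$ be the divisor $\{p_{k-1}=p_k\}$. It is isomorphic to $Z_{\bi'}$, where $\bi'$ is obtained by deleting the $k$-th letter. For $c\in\Lambda_\bR$ we define
\begin{equation*}
\Delta_\bi(c):=\sum_k\langle c,\gamma_k^\vee\rangle D_k,\qquad
T_\bi^c(F):=p_{0*}\big(\cO(\lfloor\Delta_\bi(c)\rfloor)\otimes p_l^*F\big).
\end{equation*}
For a one-letter word, $D_1$ is the zero locus of the natural map $p_1^*\cO(\rs_i\omega_i)\to p_0^*\cO(\omega_i)$. By linearity and induction on $l$ this gives
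\begin{equation}\label{eq:chevalley}
\cO(\Delta_\bi(\lambda))\cong p_0^*\cO(\lambda)\otimes p_l^*\cO(-w^{-1}\lambda),\qquad\lambda\in\Lambda.
\end{equation}
Base change and the projection formula now imply
\begin{equation}\label{eq:rules}
T^c_{\bi\bj}\cong T^c_\bi\circ T_\bj^{w^{-1}c},\qquad
T_\bi^{c+\lambda}(F)\cong\cO(\lambda)\otimes T_\bi^c(F\otimes\cO(-w^{-1}\lambda)),
\end{equation}
and, for a single letter,
\begin{equation}\label{eq:letter}
T_i^c(F)\cong\cO(-d\,\rs_i\omega_i)\otimes\pi_i^*\pi_{i*}(F\otimes\cO(d\omega_i)),\qquad d=\lfloor\langle c,\alpha_i^\vee\rangle\rfloor.
\end{equation}

\begin{lemma}\label{lem:longest}
Let $\bi$ be a reduced word for $w_\rP$, and let $c$ be generic with $0<\langle c,\alpha_j^\vee\rangle<1$ for all simple Levi roots $\alpha_j$. Then $T_\bi^c\cong\pi^*\pi_*$.
\end{lemma}

\begin{proof}
Put $\Delta=\Delta_\bi(c)$ and $q=(p_0,p_l)\colon Z_\bi\to Y\times_XY$. The divisor $\lfloor\Delta\rfloor$ is effective, and it suffices to show that $\cO\to q_*\cO(\lfloor\Delta\rfloor)$ is an isomorphism. Both schemes are flat over the last factor $Y$, so by Nakayama's lemma we may restrict to the fibers over an $\overline{\mathbb F}_p$-point of~$Y$. Then $q$ becomes a Bott--Samelson resolution $Z\to M$ of the smooth variety $M\cong\rP/\rB$. By \cite[Theorems~2.2.3 and~3.3.4]{BK}, the variety $Z$ is Frobenius split compatibly with $D=\sum D_k$, and $q_*\cO_Z\cong\cO_M$.

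Moving $c$ slightly, without changing $\lfloor\Delta\rfloor$, we may assume that $Nc\in\Lambda$ for some $N=p^e$. Let $\mathsf F$ be the $e$-th power of Frobenius. The compatible splitting maps $\mathsf F_*\cO(-D)$ to $\cO(-D)$. Twisting by $D$, we see that $\cO\to\mathsf F_*\cO((N-1)D)$ splits. Since $N(\Delta-\lfloor\Delta\rfloor)$ is an integral divisor between $0$ and $(N-1)D$, the sheaf $\cO(\lfloor\Delta\rfloor)$ is a direct summand of $\mathsf F_*\cO(N\Delta)$, which is $\mathsf F_*q^*\cO_M(Nc)$ by~\eqref{eq:chevalley}. Hence $q_*\cO(\lfloor\Delta\rfloor)$ is a summand of the vector bundle $\mathsf F_*\cO_M(Nc)$. As $q$ is birational, it is a line bundle.

If $D_k$ occurs in $\lfloor\Delta\rfloor$, then $\gamma_k$ is not simple, so $\ell(\rs_{\gamma_k}w_\rP)<l-1$. The word $\bi'$ is then not reduced, and $q$ contracts $D_k$. Thus our morphism of line bundles is an isomorphism in codimension one, hence everywhere.
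\end{proof}

\begin{corollary}\label{cor:nil}
Let $c$ be generic. If $\bi$ is not reduced, then $T_\bi^c=0$. If $\bi$ is reduced, then up to isomorphism $T_w^c:=T_\bi^c$ depends only on $w$ and $c$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:longest} for Levi subgroups of semisimple rank two, together with~\eqref{eq:rules}, shows that braid moves do not change $T_\bi^c$. By~\eqref{eq:letter} we have $T_i^cT_i^{\rs_ic}=0$, because the two integers $d$ add up to $-1$. By Tits's theorem, braid moves connect any two reduced words for $w$, and take a non-reduced word to one with two equal consecutive letters.
\end{proof}

Next we describe the dependence on the slope.

\begin{lemma}\label{lem:wall}
Let $c_-$ and $c_+$ be generic points in adjacent alcoves, separated by the hyperplane $\langle c,\gamma^\vee\rangle=d$, where $\gamma>0$, $d\in\bZ$, and $\langle c_+,\gamma^\vee\rangle>d$. If $\ell(\rs_\gamma w)=\ell(w)-1$, there is a distinguished triangle
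\begin{equation*}
T_w^{c_-}(F)\to T_w^{c_+}(F)\to T^{c_\pm}_{\rs_\gamma w}\big(F\otimes\cO(-d\,w^{-1}\gamma)\big).
\end{equation*}
Otherwise $T_w^{c_-}\cong T_w^{c_+}$.
\end{lemma}

\begin{proof}
Let $\bi$ be a reduced word for $w$. If $\gamma$ is not among the $\gamma_k$, the rounded divisors agree. Otherwise $\gamma=\gamma_j$ for a unique $j$. For a general point $c_0$ of the common wall we have
$\lfloor\Delta_\bi(c_+)\rfloor=\lfloor\Delta_\bi(c_0)\rfloor=\lfloor\Delta_\bi(c_-)\rfloor+D_j$.

Write $D_j=Z_{\bi'}$. The word $\bi'$ represents $\rs_\gamma w$, and its roots are $\gamma_k$ for $k<j$ and $\rs_\gamma\gamma_k$ for $k>j$. None of them is $\pm\gamma$, so $T^{c_0}_{\bi'}=T^{c_\pm}_{\bi'}$. Since $\rs_\gamma c_0=c_0-d\gamma$, the fractional part of $\Delta_\bi(c_0)$ restricts to that of $\Delta_{\bi'}(c_0)$. The group $\Pic(Z_{\bi'})$ is torsion free, so the $\bR$-linear extension of~\eqref{eq:chevalley} gives
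\begin{equation*}
\cO(\lfloor\Delta_\bi(c_0)\rfloor)|_{D_j}\cong\cO(\lfloor\Delta_{\bi'}(c_0)\rfloor)\otimes p_l^*\cO(-d\,w^{-1}\gamma).
\end{equation*}
The restriction sequence for $D_j$ yields the triangle with $T_{\bi'}^{c_\pm}$ in the last term, and we conclude by Corollary~\ref{cor:nil}.
\end{proof}

We also need the functors
\begin{equation*}
\widetilde T_w^c(F):=\cO(\rho)\otimes T_w^c(F\otimes\cO(-\rho))[\ell(w)].
\end{equation*}
Let $\cN_r(c)\subset\D(Y)$ be generated by the line bundles $\cO(\mu)$ with $|\mu-c|<r$. An isomorphism modulo a subcategory means an isomorphism in the Verdier quotient.

\begin{lemma}\label{lem:weights}
Let $c$ be generic.
\begin{enumerate}
\item The functor $\widetilde T_w^c$ is left adjoint to $T_{w^{-1}}^{w^{-1}c}$.
\item Let $\mu\in\Lambda$ and $\nu=w^{-1}(\mu-c)$. If $\nu$ is dominant, then $T_w^c(\cO(w^{-1}\mu))\cong\cO(\mu)$ modulo $\cN_{|\nu|}(c)$. If $\nu$ is antidominant, the same holds for $\widetilde T_w^c$.
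\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $w=\rs_i$. By~\eqref{eq:chevalley}, the relative canonical bundle of $p_1$ is
$p_0^*\cO(-\alpha_i)\cong p_0^*\cO(-\rho)\otimes p_1^*\cO(\rho)\otimes\cO(-D_1)$.
The claim follows from Grothendieck duality, since $\lfloor-a\rfloor=-\lfloor a\rfloor-1$ for $a\notin\bZ$.

(2) First let $w=\rs_i$, with $\mu$ arbitrary, and put $a=\langle\nu,\alpha_i^\vee\rangle$. By~\eqref{eq:letter}, the object $T_i^c(\cO(\rs_i\mu))$ is an iterated extension of the line bundles $\cO(c+\nu-u\alpha_i)$ with $u\in a+\bZ$, each taken once. Here $0<u\le a$ in cohomological degree $0$, or $a<u<0$ in degree~$1$. For $\widetilde T_i^c$ the ranges are $0<u<a$ in degree $-1$, or $a\le u<0$ in degree~$0$.

The value $u=a$ gives $\cO(\mu)$, and $|\nu-u\alpha_i|<|\nu|$ for all other $u$ in these ranges. So both functors take $\cN_r(\rs_ic)$ to $\cN_r(c)$. Modulo $\cN_{|\nu|}(c)$, the first takes $\cO(\rs_i\mu)$ to $\cO(\mu)$ if $a>0$, and the second does so if $a<0$. Now apply this along a reduced word for $w$. All the numbers $a$ are positive when $\nu$ is dominant, and negative when $\nu$ is antidominant.
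\end{proof}

\subsection{Semiorthogonal decompositions}\label{ss:sod}

Let $\PW$ be the set of shortest representatives of the cosets $\rW_\rP\backslash\rW$. We equip it with the {\sf weak order}: $y\le x$ if $\ell(x)=\ell(y)+\ell(y^{-1}x)$. An {\sf upper set} is a subset which contains, with each element, all larger ones.

We call $b\in\Lambda_\bR$ {\sf regular} if $-1<\langle b,\alpha_j^\vee\rangle<0$ for all simple Levi roots and $\langle b,\gamma^\vee\rangle\notin\bZ$ for all non-Levi roots. For such $b$ and $x\in\PW$ we set
\begin{equation*}
U_x^b:=\pi_*\circ T_x^b,\qquad x^*:=w_\rP xw_0\in\PW,\qquad b^*:=w_\rP(b+\rho).
\end{equation*}
The roots $\gamma_k$ of a reduced word for $x$ are non-Levi, so $U_x^b$ is well defined and locally constant in~$b$. The point $b^*$ is again regular. Let $\cU_x(b)\subset\D(X)$ be generated by the image of $U_x^b$, and put $\cV_x(b):=\cU_{x^*}(b^*)$. For $I\subset\PW$, let $\cU_I(b)$ be generated by the $\cU_x(b)$ with $x\in I$, and let $\cV_I(b)$ be generated by the $\cV_x(b)$ with $x\notin I$.

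Define $\nu_x\in\Lambda_\bR$ and $\mu_x\in\Lambda$ by
\begin{equation}\label{eq:steinberg}
\nu_x\equiv-x^{-1}b\pmod\Lambda,\qquad 0<\langle\nu_x,\alpha_i^\vee\rangle<1\ \text{ for all $i$},\qquad\mu_x:=b+x\nu_x.
\end{equation}
This makes sense because $x^{-1}$ keeps positive Levi roots positive, so that $x\alpha_i$ is either non-Levi or a simple Levi root. For generic $b$ it makes sense for all $x\in\rW$. The weights $\mu_x$ are locally constant in $b$. They are distinct, since the vectors $\mu_x-b$ lie in distinct Weyl chambers. Finally, set
\begin{equation*}
P_x:=U_x^b(\cO(x^{-1}\mu_x))\in\cU_x(b).
\end{equation*}

\begin{proposition}\label{prop:sod}
Let $b$ be regular. There are objects $Q_x\in\cV_x(b)$ with the following properties.
\begin{enumerate}
\item $\RHom(\cV_x(b),\cU_y(b))=0$ unless $y\le x$, and $\RHom(Q_x,P_x)=\bZ$.
\item $\D(X)=\langle\cU_I(b),\cV_I(b)\rangle$ for every upper set $I$.
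\item Let $I'\subset I$ be upper sets. Write $\D(X)=\langle\cU_{I'}(b),\cS,\cV_I(b)\rangle$ with $\cS=\cU_I(b)\cap\cV_{I'}(b)$, and let $\pr$ be the projection to~$\cS$. Then $\cS$ is generated by the objects $\pr P_x$ with $x\in I\setminus I'$. If $x$ minimizes $|\nu_x|$ on $I\setminus I'$, then
\begin{equation*}
\pr P_x\cong\pr\pi_*\cO(\mu_x)\cong\pr Q_x.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Assume first that $b$ is generic. Put $V_x:=\pi_*\widetilde T^b_{xw_0}$ and $Q_x:=V_x(\cO(w_0x^{-1}\mu_x))$. Lengths add in the product $xw_0=w_\rP x^*$, so Lemma~\ref{lem:longest} gives $T_{xw_0}^{b+\rho}\cong\pi^*U_{x^*}^{b^*}$. By~\eqref{eq:rules} we obtain
\begin{equation}\label{eq:vx}
V_x(F)\cong U_{x^*}^{b^*}\big(F\otimes\cO(w_0x^{-1}\rho-\rho)\big)[\ell(xw_0)],\qquad\pi^*V_x\cong\widetilde T^b_{xw_0}.
\end{equation}
In particular, the image of $V_x$ generates $\cV_x(b)$. By Lemma~\ref{lem:weights}(1),
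\begin{equation*}
\RHom(V_x(F),U_y^b(F'))\cong\RHom\big(F,T_{w_0x^{-1}}^{c}T_y^b(F')\big),\qquad c=w_0x^{-1}b.
\end{equation*}
By Corollary~\ref{cor:nil} this vanishes unless $\ell(w_0x^{-1}y)=\ell(w_0x^{-1})+\ell(y)$, that is, unless $y\le x$. For $y=x$ the composition is $T_{w_0}^c$. We have $c=\lambda-w_0\nu_x$ with $\lambda=w_0x^{-1}\mu_x$. So~\eqref{eq:rules} and Lemma~\ref{lem:longest} for $\rP=\rG$ give $T_{w_0}^c(\cO(x^{-1}\mu_x))\cong\cO(\lambda)$. This proves~(1).

Let $\cM_r\subset\D(X)$ be generated by $\pi_*\cN_r(b)$. By Lemma~\ref{lem:weights}(2),
\begin{equation}\label{eq:leading}
P_x\cong\pi_*\cO(\mu_x)\cong Q_x\qquad\text{modulo $\cM_{|\nu_x|}$}.
\end{equation}
Choose $M_x\in\{P_x,Q_x\}$ arbitrarily for each $x\in\PW$. We claim that $\cM_r$ is generated by the $M_x$ with $|\nu_x|<r$.

We show that these objects generate each $\pi_*\cO(\mu)$ with $|\mu-b|<r$, by induction on $r'=|\mu-b|$. Write $\mu-b=x(\nu_x+\lambda)$ with $x\in\rW$ and $\lambda\in\Lambda$ dominant. There are three cases.
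\begin{description}
\item[Case 1] $\lambda\ne0$. The bundle $H^0(Y,\cO(\lambda))\otimes\cO(\mu_x)$ lies in $\cN_{r'}(b)$. It is filtered by the line bundles $\cO(\mu_x+\chi)$, where $\chi$ runs over the weights of the Weyl character of highest weight~$\lambda$. The weight $\chi=x\lambda$ occurs once and gives $\cO(\mu)$. All others satisfy $|\chi|\le|\lambda|$ and $(\nu_x,x^{-1}\chi)<(\nu_x,\lambda)$, hence $|\mu_x+\chi-b|<r'$. So $\pi_*\cO(\mu)\in\cM_{r'}$.
\item[Case 2] $\lambda=0$ and $x\notin\PW$. Some reduced word for $x$ begins with a letter $j$ such that $\alpha_j$ is a Levi root. By~\eqref{eq:letter} with $d=-1$ we have $\pi_{j*}T_j^b=0$, so $\pi_*T_x^b=0$. Lemma~\ref{lem:weights}(2) gives $\pi_*\cO(\mu)\in\cM_{r'}$.
\item[Case 3] $\lambda=0$ and $x\in\PW$. By~\eqref{eq:leading}, $\pi_*\cO(\mu)$ is generated by $M_x$ and $\cM_{r'}$.
\end{description}
This proves the claim. Take $M_x=P_x$ for $x\in I$ and $M_x=Q_x$ otherwise. These objects generate all $\pi_*\cO(\mu)$, in particular all powers of an ample line bundle, hence they generate $\D(X)$. Together with~(1) this gives~(2), and applying $\pr$ gives the first assertion of~(3). If $x$ minimizes $|\nu_x|$ on $I\setminus I'$, the claim shows that $\pr$ annihilates $\cM_{|\nu_x|}$. The second assertion of~(3) then follows from~\eqref{eq:leading}.

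Now let $b$ be only regular. By~\eqref{eq:vx}, all the categories and objects above are the same for all generic points near $b$. So only the second assertion of~(3) needs an argument. Since $|\nu_y|=|\mu_y-b|$, moving $b$ slightly towards $\mu_x$ makes $x$ the unique minimizer. It remains so at a nearby generic point, where the previous argument applies.
\end{proof}

In the situation of~(3), semiorthogonality gives
\begin{equation}\label{eq:pairing}
\RHom(\pr Q,\pr P)\cong\RHom(Q,P)\qquad\text{for $Q\in\cV_{I'}(b)$, $P\in\cU_I(b)$}.
\end{equation}
Combining this with~(1) and~(3), we get

\begin{corollary}\label{cor:orthogonal}
If the elements $x\in I\setminus I'$ are pairwise incomparable and have equal norms $|\nu_x|$, then the objects $\pr\pi_*\cO(\mu_x)$ form a completely orthogonal exceptional collection generating~$\cS$.
\end{corollary}

\section{Split groups}\label{sec:split}

In this section we prove Theorems~\ref{thm:integers} and~\ref{thm:skew}. From now on $X$ is the coadjoint variety over~$\bZ$.

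\subsection{Statement of the theorem}

Let $\Phi$ be the set of short roots, $\Phi^+$ the set of positive short roots, and $\Sigma$ the set of short simple roots. Choose $\epsilon_i\in\{0,1\}$ so that $\epsilon_1=0$ and $\epsilon_i\ne\epsilon_j$ for adjacent vertices of the Dynkin diagram. For $s\in\bZ$ put
\begin{equation*}
\Pi_s:=\{\alpha_i\mid\epsilon_i\equiv s\bmod2\},\qquad\Sigma_s:=\Sigma\cap\Pi_s.
\end{equation*}
Recall that $\Aut(\rG)=\rG_{\mathrm{ad}}\rtimes\Gamma$. Let $\Gamma_0\subset\Gamma$ be the stabilizer of $\Pi_0$. It is trivial in type $\rA_{2k}$, and equals $\Gamma$ otherwise, because then $\Gamma$ fixes a vertex. Since $h$ is odd exactly in type $\rA_{2k}$, we have
\begin{equation}\label{eq:w0}
-w_0\Sigma_s=\Sigma_{s+h}.
\end{equation}

\begin{theorem}\label{thm:split}
There are subcategories $\cC_s\subset\D(X)$, $s\in\bZ$, with $\cC_{s+2}=\cC_s(1)$, and a semiorthogonal decomposition
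\begin{equation}\label{eq:main}
\D(X)=\langle\cC_{1-m},\dots,\cC_0,\cR_0,\cC_1,\dots,\cC_m\rangle
\end{equation}
with the following properties.
\begin{enumerate}
\item $\cC_s$ is generated by an exceptional collection indexed by $\Sigma_{s+1}$.
\item $\cR_0$ is generated by exceptional objects $E_\alpha$, $\alpha\in\Sigma$. For $\alpha\ne\alpha'$ we have
\begin{equation*}
\RHom(E_\alpha,E_{\alpha'})=
\begin{cases}
\bZ,&\text{if $\alpha\in\Sigma_1$ and $\alpha'\in\Sigma_0$ are adjacent,}\\
0,&\text{otherwise.}
\end{cases}
\end{equation*}
\item After base change to an affine scheme $S$, the group $(\rG_{\mathrm{ad}}\rtimes\Gamma_0)(S)$ preserves each component. Locally on $S$ it permutes the above objects, up to isomorphism, according to the action of $\Gamma_0$ on $\Sigma$.
\end{enumerate}
\end{theorem}

\subsection{Short roots and walls}

The map $x\mapsto\beta=-x^{-1}\theta$ is a bijection $\PW\to\Phi$. We denote its inverse by $\beta\mapsto x_\beta$ and use $\beta$ as an index in place of~$x_\beta$. We have $x\rs_i\in\PW$ and $x<x\rs_i$ exactly when $x\alpha_i$ is a positive non-Levi root, that is, when $\langle\beta,\alpha_i^\vee\rangle<0$. As $\beta$ is short, such a step adds $\alpha_i$ to $\beta$, except that $-\alpha_i$ goes to $\alpha_i$. These steps generate the weak order, and
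\begin{equation}\label{eq:length}
\ell(x_\beta)=
\begin{cases}
\hgt\theta+\hgt\beta,&\text{if $\beta<0$,}\\
\hgt\theta+\hgt\beta-1,&\text{if $\beta>0$.}
\end{cases}
\end{equation}
The involution $x\mapsto x^*$ becomes $\beta\mapsto w_0\beta$.

We use the line of slopes
\begin{equation*}
b(t):=\tfrac12(t\theta+\eta-\rho),\qquad\eta:=\sum_j\epsilon_j\langle\theta,\alpha_j^\vee\rangle\omega_j,\qquad t\in\bR,
\end{equation*}
and write $\cU_\beta(t)$ for $\cU_\beta(b(t))$, and so on. The point $b(t)$ pairs to $-\frac12$ with the simple Levi coroots, and $\langle\theta,\gamma^\vee\rangle\in\{1,2\}$ for positive non-Levi roots. Hence $b(t)$ is regular for $t\notin\frac12\bZ$.

Let $\rho_\rP$ be the half-sum of the positive Levi roots. The coroot $\theta^\vee$ is the highest one and has height $m$, so $\rs_\theta$ makes all positive non-Levi roots negative. Therefore $2(\rho-\rho_\rP)=\rho-\rs_\theta\rho=m\theta$. Since $w_\rP b(t)=b(t)+\rho_\rP$ and $w_\rP\rho=\rho-2\rho_\rP$, we get $b(t)^*=b(t+m)$. Together with~\eqref{eq:rules} this gives
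\begin{equation}\label{eq:period}
\cV_\beta(t)=\cU_{w_0\beta}(t+m),\qquad\cU_\beta(t+2)=\cU_\beta(t)\otimes\cO(1).
\end{equation}

We say that $\beta\to\beta'$ is an {\sf edge} if $x_{\beta'}=\rs_\gamma x_\beta$ for a positive root $\gamma$ and $\ell(x_{\beta'})=\ell(x_\beta)-1$. The edge is {\sf active} at $t$ if $\langle b(t),\gamma^\vee\rangle\in\bZ$.

\begin{lemma}\label{lem:edges}
The edges, and the values of $t$ at which they are active, are as follows:
\begin{equation*}
\begin{array}{cll}
\textup{(a)}&\beta\to\beta-\alpha_j,\ \text{both positive},&t\in\epsilon_j+2\bZ;\\
\textup{(b)}&\beta\to\beta-\alpha_j,\ \text{both negative},&t\in\epsilon_j+1+2\bZ;\\
\textup{(c)}&\alpha_i\to-\alpha_i,\ \alpha_i\in\Sigma,&t\in\frac12+\bZ;\\
\textup{(d)}&\alpha_i\to-\alpha_j,\ \alpha_i,\alpha_j\in\Sigma\text{ adjacent},&t\in\epsilon_i+2\bZ.
\end{array}
\end{equation*}
Moreover, if $\beta\in\Sigma_0\cup(-\Sigma_1)$ and $t\ne0$ is small, then $\nu_\beta(t)=\frac12(\rho+t\beta)$.
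\end{lemma}

\begin{proof}
For an edge put $\delta=-x_\beta^{-1}\gamma>0$. Then $\beta'=\rs_\delta\beta$, so $\beta-\beta'$ is a multiple of $\delta$. By~\eqref{eq:length} only the listed pairs can occur, with $\delta$ equal to $\alpha_j$, $\alpha_j$, $\alpha_i$, and $\alpha_i+\alpha_j$, respectively. Conversely, for these pairs $\beta'=\rs_\delta\beta$ and $\langle\beta,\delta^\vee\rangle>0$. So $x_\beta\rs_\delta$ is shorter than $x_\beta$ and lies in the coset of $x_{\beta'}$, hence equals $x_{\beta'}$ by~\eqref{eq:length}.

Write $-2x_\beta^{-1}b(t)=t\beta+v$ with $v=x_\beta^{-1}(\rho-\eta)$, and put $v_j=\langle v,\alpha_j^\vee\rangle$, $\beta_j=\langle\beta,\alpha_j^\vee\rangle$. We claim that
\begin{equation}\label{eq:parity}
v_j\equiv1+e_j\beta_j\pmod2,\qquad\text{where }
e_j=\begin{cases}\epsilon_j,&\text{if $\beta<0$,}\\ \epsilon_j+1,&\text{if $\beta>0$.}\end{cases}
\end{equation}
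For $\beta=-\theta$ this is the definition of $\eta$. Consider a step $\beta\mapsto\rs_i\beta$ up the weak order, and let $a_{ij}=\langle\alpha_i,\alpha_j^\vee\rangle$. If $\beta_i=-1$, the two sides of~\eqref{eq:parity} change modulo $2$ by $(1+e_i)a_{ij}$ and $e_ja_{ij}$. These agree, since $a_{ij}$ is even unless $i$ and $j$ are adjacent. If $\beta=-\alpha_i$, then $v_i$ is odd and both sides change by $a_{ij}$. This proves~\eqref{eq:parity}.

An edge is active exactly when $\langle t\beta+v,\delta^\vee\rangle\in2\bZ$. In the four cases this number is $t+v_j$, $t+v_j$, $2t+v_i$, and $t+v_i+v_j$, and~\eqref{eq:parity} gives the stated values of~$t$. Finally, for $\beta\in\Sigma_0\cup(-\Sigma_1)$ all the $v_j$ are odd by~\eqref{eq:parity}, which gives the formula for $\nu_\beta(t)$.
\end{proof}

To compare the two sides of a point $t_0\in\frac12\bZ$, we replace the line $b(t)$ by a nearby generic parallel line. Near $b(t_0)$ it crosses the walls one at a time, each in the direction of Lemma~\ref{lem:wall}. Recall from Case~2 above that $\pi_*T_x^b=0$ for $x\notin\PW$. So the functor $U_\beta$ changes only at the walls of edges $\beta\to\beta'$ active at $t_0$. At such a wall $U_{\beta'}$ does not change, and there is a triangle
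\begin{equation}\label{eq:triangle}
U_\beta^{\mathrm{before}}(F)\to U_\beta^{\mathrm{after}}(F)\to U_{\beta'}\big(F\otimes\cO(x_{\beta'}^{-1}b(t_0)-x_\beta^{-1}b(t_0))\big).
\end{equation}
Thus the images of any two of these three functors generate the image of the third. In particular, $\cU_I(t)$ is the same on both sides of $t_0$ if no edge active at $t_0$ leaves~$I$.

For $s\in\bZ$ we can therefore define
\begin{equation*}
\begin{aligned}
\cH_s&:=\cU_{\Phi^+\setminus\Sigma_s}(t),&\quad\cK_s&:=\cU_{\Phi^+\cup(-\Sigma_{s+1})}(t),&\quad&0<|t-s|<\tfrac12,\\
\cH_{s+1/2}&:=\cU_{\Phi^+\setminus\Sigma}(t),&\cK_{s+1/2}&:=\cU_{\Phi^+\cup(-\Sigma)}(t),&&0<|t-s-\tfrac12|<\tfrac12.
\end{aligned}
\end{equation*}
Indeed, no active edge leaves these four sets, by Lemma~\ref{lem:edges} and because two simple roots with the same $\epsilon$ never add up to a root. All four are upper sets. By Proposition~\ref{prop:sod}(2), \eqref{eq:w0} and~\eqref{eq:period}, for all $t\in\frac12\bZ$ we have
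\begin{equation}\label{eq:halves}
\D(X)=\langle\cH_t,\cK_{t+m}\rangle=\langle\cK_t,\cH_{t+m}\rangle,\qquad\cH_{t+2}=\cH_t(1).
\end{equation}
By definition, for $s\in\bZ$ there are inclusions
\begin{equation}\label{eq:inclusions}
\cH_{s\pm1/2}\subset\cH_s\subset\cK_s\subset\cK_{s\pm1/2}.
\end{equation}

\begin{lemma}\label{lem:flip}
For $s\in\bZ$ the category $\cK_{s+1/2}$ is generated by $\cK_s$ and $\cH_{s+1}$.
\end{lemma}

\begin{proof}
Let $s<t_-<s+\frac12<t_+<s+1$. The category $\cK_{s+1/2}$ is generated by $\cK_s$ and the categories $\cU_{-\alpha}(t_-)$ with $\alpha\in\Sigma_s$. For such $\alpha$ we have $\cU_\alpha(t_-)\subset\cK_s$ and $\cU_\alpha(t_+)\subset\cH_{s+1}$. Now apply~\eqref{eq:triangle} to the edge $\alpha\to-\alpha$.
\end{proof}

\subsection{A maximum principle}

The following combinatorial lemma handles simultaneous crossings.

\begin{lemma}\label{lem:cube}
Let $a_1,\dots,a_d>0$, and write $a(K)=\sum_{k\in K}a_k$. Let $\fS_0,\dots,\fS_d$ be sets of subsets of $\{1,\dots,d\}$. Assume that for each $k$ and each $K\not\ni k$, we have $K\in\fS_{k-1}$ if and only if $K\in\fS_k$, and that the number of true statements among
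\begin{equation*}
K\in\fS_k,\qquad K\cup\{k\}\in\fS_{k-1},\qquad K\cup\{k\}\in\fS_k
\end{equation*}
is not equal to one. Then either all the $\fS_k$ are empty, or there are $K_-\in\fS_0$ and $K_+\in\fS_d$ with $a(K_-)+a(K_+)\ge a_1+\dots+a_d$.
\end{lemma}

\begin{proof}
If one of the $\fS_k$ is empty, then all are. Assume they are nonempty and use induction on $d$, the case $d=0$ being trivial. Among the $K\subset\{2,\dots,d\}$ such that $K$ or $K\cup\{1\}$ lies in $\fS_1$, choose one with maximal $a(K)$.

Suppose $K\cup\{1\}\in\fS_1$. Apply induction to the members of $\fS_1,\dots,\fS_d$ that contain~$1$. By maximality of $a(K)$ we get $K_+\in\fS_d$ with $a(K)+a(K_+)\ge a_1+\dots+a_d$. One of $K$ and $K\cup\{1\}$ lies in $\fS_0$, and we take it as $K_-$.

Otherwise $K\in\fS_1$, and hence $K_-:=K\cup\{1\}\in\fS_0$. Induction applied to the members that do not contain $1$ gives $K_+\in\fS_d$ with $a(K)+a(K_+)\ge a_2+\dots+a_d$.
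\end{proof}

\begin{proposition}\label{prop:maximum}
Let $u\in\bZ$. If $F\in\D(X)$ is right orthogonal to $\cH_u$ and to $\cH_{u+m-1/2}$, then it is right orthogonal to $\cH_s$ for all integers $u\le s\le u+m-1$.
\end{proposition}

\begin{proof}
We use the classical description of the Coxeter plane: the Perron--Frobenius eigenvector of the Dynkin diagram consists of numbers $a_i>0$ with
\begin{equation*}
-\sum_{i\ne j}\langle\alpha_j,\alpha_i^\vee\rangle a_i=2\cos(\pi/h)\,a_j.
\end{equation*}
Let $f_s$ be the linear function with $f_s(\alpha_j)=0$ for $\alpha_j\in\Pi_s$ and $f_s(\alpha_j)=a_j$ otherwise. It is positive on $\Phi^+\setminus\Sigma_s$, and $f_{s-1}=f_{s+1}$. Let $w_s$ be the product of the commuting reflections in the roots of $\Pi_s$. Evaluating on simple roots, we see that
\begin{equation}\label{eq:coxeter}
f_{s+1}(\beta)+f_{s+1}(w_s\beta)=2\cos(\pi/h)f_s(\beta).
\end{equation}

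Call $\beta\in\Phi^+$ {\sf occupied} at time $t$ if $\RHom(\cU_\beta(t),F)\ne0$. The reflections in the roots of $\Pi_s$ act on $\Phi^+\setminus\Sigma_s$. Each orbit is a cube $\{\beta_0+\sum_{j\in K}\alpha_j\mid K\subset J\}$ with opposite vertices $\beta_0$ and $w_s\beta_0$, and $f_s$ is constant on it. By Lemma~\ref{lem:edges}, the edges active at $s$ that start in a cube are exactly the edges of this cube. Two of them have the same wall if and only if they are parallel, because the root of an edge $\beta\to\beta-\alpha_j$ is $-x_\beta\alpha_j$.

Number the elements of $J$ in the order in which their walls are crossed. By~\eqref{eq:triangle}, the sets of occupied vertices between successive crossings satisfy the hypotheses of Lemma~\ref{lem:cube}. Using~\eqref{eq:coxeter}, we conclude that either the cube is unoccupied on both sides of $s$, or it has a vertex $\beta_-$ occupied just before $s$ and a vertex $\beta_+$ occupied just after $s$ with
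\begin{equation}\label{eq:convex}
f_{s-1}(\beta_-)+f_{s+1}(\beta_+)\ge2\cos(\pi/h)f_s(\beta_0).
\end{equation}

For $u\le s\le u+m-1$ let $g_s\ge0$ be the maximum of $f_s$ on the roots occupied at a time close to $s$, or zero if there are none. By the above, $g_s$ is the same on both sides of $s$. It vanishes exactly when $F\in\cH_s^\perp$, so $g_u=0$. Put also $g_{u+m}:=0$. We claim that
\begin{equation}\label{eq:sturm}
g_{s-1}+g_{s+1}\ge2\cos(\pi/h)\,g_s,\qquad u<s<u+m.
\end{equation}
We may assume $g_s>0$, and apply~\eqref{eq:convex} to a cube on which $g_s$ is attained. It suffices to check that $f_{s\pm1}(\beta_\pm)\le g_{s\pm1}$. If $\beta_\pm$ is simple, it lies in $\Sigma_{s+1}$ and $f_{s\pm1}(\beta_\pm)=0$. This is always the case for $\beta_+$ when $s=u+m-1$, since $F\in\cH_{u+m-1/2}^\perp$. If $\beta_\pm$ is not simple, no edge starting at it is active at $s\pm\frac12$. So it is still occupied at times close to $s\pm1$, and the inequality follows.

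Multiply~\eqref{eq:sturm} by $\sin(\pi(s-u)/m)$ and sum over $s$. We obtain
\begin{equation*}
\big(\cos(\pi/m)-\cos(\pi/h)\big)\sum_{u<s<u+m}g_s\sin(\pi(s-u)/m)\ge0.
\end{equation*}
The first factor is negative because $m<h$. Hence all the $g_s$ vanish.
\end{proof}

\subsection{Rectangular part}

For $s\in\bZ$ we define $\cC_s$ by the semiorthogonal decomposition
\begin{equation}\label{eq:column}
\cH_s=\langle\cH_{s-1/2},\cC_s\rangle,\qquad\text{so that}\qquad\cC_s=\cH_s\cap\cK_{s+m-1/2}.
\end{equation}
Then $\cC_{s+2}=\cC_s(1)$ by~\eqref{eq:halves}.

\begin{lemma}\label{lem:column}
The category $\cC_s$ is generated by an exceptional collection indexed by $\Sigma_{s+1}$.
\end{lemma}

\begin{proof}
Fix $s-\frac12<t<s$. Pass from $\Phi^+\setminus\Sigma$ to $\Phi^+\setminus\Sigma_s$ by adding the $\Gamma_0$-orbits in $\Sigma_{s+1}$ one at a time. All the intermediate sets are upper sets. The elements of one orbit are incomparable, and their norms $|\nu_\beta|$ are equal because $\Gamma_0$ fixes $b(t)$. So Corollary~\ref{cor:orthogonal} applies at each step.
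\end{proof}

\begin{proposition}\label{prop:rectangular}
For $s\in\bZ$ we have $\cH_s=\langle\cC_{s-m+1},\dots,\cC_s\rangle$.
\end{proposition}

\begin{proof}
Let $F\in\cC_s$ and put $u=s+m$. By~\eqref{eq:halves} and~\eqref{eq:column}, $F$ is right orthogonal to $\cK_u\supset\cH_u$ and to $\cH_{u+m-1/2}$. By Proposition~\ref{prop:maximum} it is right orthogonal to $\cH_u,\cH_{u+1},\dots,\cH_{u+m-1}$. Using Lemma~\ref{lem:flip} and~\eqref{eq:inclusions} repeatedly, we see that it is right orthogonal to $\cK_t$ for all $t\in\frac12\bZ$ with $u\le t\le u+m-1$. By~\eqref{eq:halves} this means that
\begin{equation*}
\cC_s\subset\cH_t\qquad\text{for $t\in\tfrac12\bZ$, $s\le t\le s+m-1$}.
\end{equation*}
Hence the categories $\cC_{s-m+1},\dots,\cC_s$ lie in $\cH_s$. They are semiorthogonal, because $\cC_j\subset\cH_{k-1/2}\subset\cC_k^\perp$ for $0<k-j<m$.

By Lemma~\ref{lem:column} they generate an admissible subcategory. Let $F\in\cH_s$ be right orthogonal to it. Then $F\in\cH_{s-1/2}\subset\cH_{s-1}$ by~\eqref{eq:column}. Repeating this $m$ times gives $F\in\cH_{s-m}$. But $\RHom(\cH_s,\cH_{s-m})=0$ by~\eqref{eq:halves} and~\eqref{eq:inclusions}, so $F=0$.
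\end{proof}

\subsection{Residual category}

Set $\cR_0:=\cK_0\cap\cK_m$. By~\eqref{eq:halves} we have $\D(X)=\langle\cH_0,\cR_0,\cH_m\rangle$, and Proposition~\ref{prop:rectangular} turns this into~\eqref{eq:main}. Let $\pr$ be the projection to $\cR_0$.

\begin{proposition}\label{prop:residual}
The category $\cR_0$ is as described in Theorem~\textup{\ref{thm:split}(2)}.
\end{proposition}

\begin{proof}
Choose small $t_-<0<t_+$. For both slopes $b(t_\pm)$, the category $\cR_0$ is the category $\cS$ of Proposition~\ref{prop:sod}(3) with $I\setminus I'=\Sigma_0\cup(-\Sigma_1)$. The elements of this set are pairwise incomparable in the weak order. For $\beta$ in this set, denote the corresponding objects by $P_\beta^\pm$ and $Q_\beta^\pm$. By Proposition~\ref{prop:sod}(1), for either choice of the sign,
\begin{equation}\label{eq:delta}
\RHom(Q_\beta^\pm,P_{\beta'}^\pm)=
\begin{cases}\bZ,&\text{if $\beta=\beta'$,}\\0,&\text{otherwise.}\end{cases}
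\end{equation}
By Lemma~\ref{lem:edges}, for both slopes
\begin{equation}\label{eq:mu}
\mu_\beta=b(0)+\tfrac12x_\beta\rho,\qquad 4|\nu_\beta(t)|^2=|\rho|^2+(t^2\pm t)|\theta|^2,
\end{equation}
where the sign is that of $\beta$. So the roots in $\Sigma_0$ minimize the norm at $t_-$, and those in $-\Sigma_1$ minimize it at $t_+$. By Proposition~\ref{prop:sod}(3) we can set
\begin{equation*}
E_\alpha:=\pr P^-_\alpha[1]\cong\pr Q^-_\alpha[1]\quad(\alpha\in\Sigma_0),\qquad
E_\alpha:=\pr P^+_{-\alpha}\cong\pr Q^+_{-\alpha}\quad(\alpha\in\Sigma_1).
\end{equation*}

For $\alpha\in\Sigma_1$ no edge starting at $-\alpha$ is active at $0$, so $P^+_{-\alpha}\cong P^-_{-\alpha}$. Therefore the $E_\alpha$ generate $\cR_0$. Moreover, \eqref{eq:pairing} and~\eqref{eq:delta} show that they are exceptional, and that for $\alpha\ne\alpha'$ we have $\RHom(E_\alpha,E_{\alpha'})=0$ unless $\alpha\in\Sigma_1$ and $\alpha'\in\Sigma_0$. In the remaining case
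\begin{equation*}
\RHom(E_\alpha,E_{\alpha'})\cong\RHom(Q^+_{-\alpha},P^-_{\alpha'}[1]).
\end{equation*}
The edges starting at $\alpha'$ and active at $0$ end at the roots $-\alpha''$, where $\alpha''\in\Sigma_1$ is adjacent to $\alpha'$. By~\eqref{eq:mu} we have $x_\beta^{-1}\mu_\beta=x_\beta^{-1}b(0)+\frac12\rho$. So the triangles~\eqref{eq:triangle} give a morphism $P^-_{\alpha'}\to P^+_{\alpha'}$ whose cone is an iterated extension of the objects $P^+_{-\alpha''}$, each taken once. By~\eqref{eq:delta}, the complex in question is $\bZ$ if $\alpha$ is adjacent to $\alpha'$, and zero otherwise.
\end{proof}

\subsection{Automorphisms}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:split}}]
Only part~(3) remains. For an upper set $I$, the base change of $\cU_I(t)$ to $S$ is generated by the images of the base changed functors $U_\beta$, $\beta\in I$. These functors commute with $\rG_{\mathrm{ad}}(S)$, because the divisors $D_k$ are invariant. For $\sigma\in\Gamma$ we have
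\begin{equation}\label{eq:sigma}
\sigma_*\cU_\beta(b)=\cU_{\sigma\beta}(\sigma b),
\end{equation}
and $\Gamma_0$ fixes $b(t)$ and all the upper sets used above. So the group preserves all our decompositions, including those in the proof of Lemma~\ref{lem:column}, and commutes with their projection functors.

Each of our exceptional objects is a projection of $\pi_*\cO(\mu_\beta)$, up to a shift that is constant on $\Gamma_0$-orbits. An element of $\rG_{\mathrm{ad}}(S)$ preserves $\cO(\mu_\beta)$ up to a line bundle on $S$, and $\sigma\in\Gamma_0$ takes it to $\cO(\mu_{\sigma\beta})$. This proves~(3).
\end{proof}

Put $\cA:=\langle\cC_{1-m},\cC_{2-m}\rangle$ and let $\cR$ be the left mutation of $\cR_0$ through $\cH_0$. Then~\eqref{eq:main} becomes
\begin{equation}\label{eq:final}
\D(X)=\langle\cR,\cC_{1-m},\dots,\cC_m\rangle=\langle\cR,\cA,\cA(1),\dots,\cA(m-1)\rangle.
\end{equation}
Orient $\sQ$ from $\Sigma_1$ to $\Sigma_0$. The object $E:=\bigoplus E_\alpha$ generates $\cR_0$ and $\RHom(E,E)=\bZ\sQ$. By tilting theory, $\cR\cong\cR_0\cong\D(\bZ\sQ)$.

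\begin{proof}[Proof of Theorem~\textup{\ref{thm:integers}}]
Outside type $\rA_{2k}$ we have $\Gamma_0=\Gamma$, and~\eqref{eq:final} is the required decomposition.

In type $\rA_{2k}$ we use~\cite[Theorem~2.1]{KS}. It says that over any field the line bundles
\begin{equation*}
\cO,\ \cO(1,0),\ \cO(0,1),\ \dots,\ \cO(k,0),\ \cO(0,k)
\end{equation*}
and their twists by $\cO(j,j)$, $0\le j\le 2k-1$, form a full exceptional collection. A perfect complex over $\bZ$ or over $X$ vanishes if its reductions modulo all primes do. So this collection is exceptional and full over $\bZ$, and its blocks are visibly invariant.

Finally, $\RHom$ commutes with base change, and the powers of $\cO(1)$ generate over any ring. So both statements persist over any commutative ring.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:skew}}]
Here $m=n$, $\theta=\omega_1+\omega_n$, $\eta=\omega_n$, and $\cO(0,1)=\cO(\omega_n)$. Hence $\sigma b(t)+\omega_n=b(t+1)$ and $\sigma\Sigma_s=\Sigma_{s+1}$. By~\eqref{eq:rules} and~\eqref{eq:sigma} we get $\Psi(\cH_t)=\cH_{t+1}$ for $t\in\frac12\bZ$, and so $\Psi(\cC_s)=\cC_{s+1}$. Each $\Sigma_s$ has $k$ elements, so~\eqref{eq:final} proves the theorem with $\cC=\cC_{1-n}$.
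\end{proof}

\begin{remark}
Over an algebraically closed field, the rank of $K_0(\cR)$ in Theorem~\ref{thm:integers} is the smallest possible for an invariant decomposition~\eqref{eq:lefschetz}. Indeed, $K_0(X)$ has rank $(m+1)|\Sigma|$, so the rank of $K_0(\cR)$ is always congruent to $|\Sigma|$ modulo $m$, and $|\Sigma|<m$ outside type~$\rA$. In type $\rA_n$ with odd $n$, the diagram involution fixes $n+1$ Schubert classes. So its trace on $K_0(\cR)$ is $1$ modulo $n$, and the rank is a nonzero multiple of~$n$.
\end{remark}

\section{Twisted forms}\label{sec:forms}

In this section we prove Theorem~\ref{thm:forms}.

\subsection{Rectangular part}

The scheme $\cX$ is the twist of $X_S$ by an \'etale locally trivial $\Aut(\rG)$-torsor. Any $\Gamma$-invariant element of the root lattice extends to a character of $\rB_{\mathrm{ad}}\rtimes\Gamma$ trivial on $\Gamma$. It therefore defines an $\Aut(\rG)$-equivariant line bundle on $Y$. In particular, $\cO(1)$ descends to~$\cX$.

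By \cite[Theorems~1.3 and~1.4]{AE}, semiorthogonal decompositions linear over the base satisfy fppf descent: a decomposition over a cover $S'\to S$ comes from $S$ if its two pullbacks to $S'\times_SS'$ agree. The decomposition of Theorem~\ref{thm:integers} is preserved by the points of $\Aut(\rG)$ with values in any affine scheme, so it descends to $\cX$. This settles type $\rA_{2k}$. In the other types~\eqref{eq:main} descends as well, and mutation identifies $\cR$ with the descended category $\cR_0$.

\subsection{Residual category}

Fix generators of the nonzero groups $\mathrm{Hom}(E_\alpha,E_{\alpha'})$, $\alpha\ne\alpha'$. They give an isomorphism $\iota\colon\bZ\sQ\to\mathrm{End}(E)$. For $S'$ \'etale over $S$, consider the groupoid of pairs $(E',\iota')$, where $E'\in(\cR_0)_{S'}$ and $\iota'$ is an isomorphism of $\cQ_{S'}$ with the sheaf of relative endomorphisms of $E'$. We require the pair to be \'etale locally isomorphic to $(E,\iota)$ under a trivialization of the torsor.

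This condition does not depend on the trivialization. Indeed, by Theorem~\ref{thm:split}(3) a change of trivialization locally permutes the $E_\alpha$ according to its image in $\Gamma$, and takes the chosen generators to unit multiples of the chosen generators. Since $\sQ$ is a tree, these units can be removed by rescaling the~$E_\alpha$.

The object $E$ has no negative self-extensions, so such pairs glue and form a stack. Since $\sQ$ is connected, the center of $\cQ$ is $\cO_S$, and the automorphism group of a pair is $\Gm$. Thus the stack is a $\Gm$-gerbe. Its universal object $\mathcal E$ is twisted by a class which we denote by $-\xi$. The functor
\begin{equation*}
M\mapsto M\otimes_\cQ\mathcal E
\end{equation*}
takes $\xi$-twisted perfect complexes of right $\cQ$-modules to $\cR_0$. It is an equivalence \'etale locally on $S$ by tilting theory, hence an equivalence by descent.

It remains to identify $\xi$. Choose a $\Gamma$-fixed $\beta\in\Sigma_0\cup(-\Sigma_1)$. The weight
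\begin{equation*}
\mu:=\mu_\beta=\tfrac12(\eta-\rho+x_\beta\rho)
\end{equation*}
is $\Gamma$-invariant, and the corresponding summand of $E$ is $\pr\pi_*\cO(\mu)$ up to a shift. Taking this summand maps our gerbe to the $\Gm$-gerbe of objects locally isomorphic to $\pr\pi_*\cO(\mu)$. The functor $\pr\pi_*$ maps to the same target the $\Gm$-gerbe of line bundles of class $\mu$ on the scheme of Borel subgroups of $\cG$. Both maps are compatible with scalars, so they are equivalences.

Hence, up to sign, $\xi$ is the obstruction to the existence of a line bundle of class $\mu$, that is, the Tits class of~$\mu$ (cf.~\cite{Ti}). It vanishes if $\cG$ has a Borel subgroup, because line bundles can be rigidified along a section. It also vanishes if $\mu$ lies in the root lattice, as we saw above.

The last condition is automatic in types $\rE_8$, $\rF_4$, and $\rG_2$. In type $\rE_6$ it holds because $\Gamma$ acts by $-1$ on the quotient $\bZ/3$ of $\Lambda$ by the root lattice. In type $\rE_7$ we have $\eta=0$ and $\epsilon_7=1$, and we take $\beta=-\alpha_7$. The coefficient of $\alpha_7$ in $\theta$ is $1$, so $\rs_7$ does not occur in $x_\beta$, and the coefficient of $\alpha_7$ in $\mu$ is zero. For weights outside the root lattice this coefficient is not an integer. So $\xi=0$ in all exceptional types, and Theorem~\ref{thm:forms} is proved.\qed

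\end{document}
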